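# How many rational caustics characterize the ellipse?

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any two rational rotation numbers we construct non-elliptic analytic billiard tables, arbitrarily close to the disc, with an invariant circle of periodic points for each of them. This answers a question of Genin and Tabachnikov and disproves Tabachnikov's conjecture on the pair 1/2, 1/3. We also show that analytic tables with infinitely many such circles are dense. Both results hold for Birkhoff, outer and symplectic billiards. In the opposite direction, we prove the local Birkhoff conjecture at every noncircular ellipse from finitely many rational caustics, chosen in any prescribed interval of rotation numbers.

## 1. Introduction

A *table* is a bounded convex plane domain whose boundary is at least $C^3$ and has positive curvature. For a reduced fraction $\rho=p/q$, a *$\rho$-circle* is an invariant graph in the phase cylinder all of whose points are periodic with rotation number $\rho$. For Birkhoff billiards, its envelope is called an (integrable) rational caustic. A table has a $1/2$-circle exactly when it has constant width.

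The Birkhoff conjecture says that only ellipses are integrable. The perturbative approach to it rests on the fragility of $\rho$-circles. Fierobe and Sorrentino [FS], extending [AMS], showed that in an analytic family of tables a $\rho$-circle exists either for all parameters or for a discrete set. We ask which collections of these circles can coexist outside the ellipses.

### Previous results

*One circle does not force an ellipse.* Examples are due to Innami [I1], Baryshnikov–Zharnitsky [BZ] and, for outer billiards, Genin–Tabachnikov [GT]. Kaloshin and Zhang [KZ] proved that tables with one rational caustic are dense.

*Suitable infinite families do.* Avila–De Simoi–Kaloshin [ADK] and Kaloshin–Sorrentino [KS] proved that a table close to an ellipse with all the caustics $1/q$, $q\ge3$, is an ellipse. Koval [Ko] used only caustics near the boundary, for almost every ellipse. Recently Huang [H] treated every noncircular ellipse, using an infinite sequence of rationals in any interval. Global results include [I2] and [BM]. All these theorems assume infinitely many invariant curves.

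*The intermediate range was open.* Genin and Tabachnikov [GT] asked whether two circles of periodic points can coexist in a non-elliptic inner or outer billiard; this is also Question 4.7 of [BMMT]. Tabachnikov conjectured that near the disc no other table of constant width has a $1/3$-circle; see [KK, KR, Z]. Whether several rational caustics can be created simultaneously by a small perturbation is raised in [KK].

### New results

We describe a table by a positive $2\pi$-periodic function $h$. It is the radial function for Birkhoff and symplectic billiards, and the support function for outer billiards.

**Theorem 1.** *Consider Birkhoff, outer or symplectic billiards. Let $\rho_1\ne\rho_2$ be rationals in $(0,1/2)$; for Birkhoff billiards $1/2$ is also allowed. Let $Q$ be their least common denominator and $n=Q+1$. For every small $\varepsilon>0$ there is an analytic table with $n$-fold rotational symmetry and*
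$$h=1+\varepsilon\cos n\theta+O(\varepsilon^2),$$
*uniformly in a fixed complex strip, that has a $\rho_1$-circle and a $\rho_2$-circle.*

These tables are not ellipses. In particular, **there are noncircular analytic tables of constant width, arbitrarily close to the disc, with a convex caustic of 3-periodic orbits.**

**Theorem 2.** *In each of the three models, every analytic table is a limit, uniformly in some complex strip, of non-elliptic analytic tables that have $1/q$-circles for infinitely many $q$. Such tables are therefore $C^\infty$-dense. For Birkhoff billiards the corresponding caustics are analytic and strictly convex.*

So the number of rational caustics alone never characterizes the ellipse. Nevertheless, a well-chosen finite set does so locally.

**Theorem 3.** *Let $\mathcal E$ be a noncircular ellipse and $I\subset(0,1/2)$ a nonempty open interval. There are a finite set $\mathcal R\subset I\cap\mathbb Q$, an integer $k$ and a $C^k$-neighbourhood of $\mathcal E$ in which every Birkhoff table having a $\rho$-circle for each $\rho\in\mathcal R$ is an ellipse.*

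**Corollary 4.** *Let $\mathcal K$ be a $C^\infty$-compact set of tables containing no disc. There is $N$ such that every table in $\mathcal K$ with convex rational caustics for all $p/q\in(0,1/2)$, $q\le N$, is an ellipse.*

We do not prove the Birkhoff conjecture itself. Theorem 3 does not cover the disc, and its proof gives no explicit bound for $\mathcal R$ or $k$. It uses the known description of the solutions of the full linearized problem, recalled as Fact 6. For $I=(0,1/2)$ this description comes from [KS]; for general $I$ it comes from the preprint [H].

**Remark.** Theorem 1 contradicts the main statement of the preprint [KK], that deformations of the disc preserving the $1/2$- and $1/(2l+1)$-caustics are trivial. The proof there uses a lemma asserting that an analytic periodic function of constant modulus on the real line is constant. This fails for $e^{it}$. In the case $1/2$, $1/3$, a multiple of $e^{it}$ is exactly the function produced by the deformation $\cos7\theta$.

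### Method

For Theorems 1 and 2, each invariant circle is parametrized by a complex annulus in the complexified boundary. We arrange that each annulus sticks out of the others along a fundamental domain of its dynamics. A deformation with poles on that arc corrects one circle and affects the others only by a regular term. This gives the right inverse needed for a Newton scheme in the Lagrangian form of Levi and Moser [LM]. Near the disc we also move poles outward, as in the proof of Runge's theorem.

For Theorem 3 we show that finitely many linearized equations already imply an a priori estimate of Lasota–Yorke type.

## 2. A Newton scheme for several circles

### 2.1. The equation

Put $L(x,y)=\Lambda(y-x,h(x),h(y))$, where $\Lambda(d,r_0,r_1)$ is
$$\sqrt{r_0^2+r_1^2-2r_0r_1\cos d},\qquad r_0r_1\sin d,\qquad \frac{2r_0r_1-(r_0^2+r_1^2)\cos d}{2\sin d}$$
for Birkhoff, symplectic and outer billiards respectively. The sums $\sum L(x_l,x_{l+1})$ are the perimeter of an inscribed polygon, twice its area, and the area of a circumscribed polygon. Their critical configurations are the billiard orbits. In this section $\Lambda$ may be any real-analytic function.

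Fix $\omega=2\pi p/q$ with $p,q$ coprime, and write
$$f^\pm=f(\cdot\pm\omega),\qquad Pf=\frac1q\sum_{l=0}^{q-1}f(\cdot+l\omega),\qquad P^0f=Pf-\frac1{2\pi}\int_0^{2\pi}f .$$
Let $x(\theta)$ be the lift of an orientation-preserving circle diffeomorphism. If
$$E:=\partial_2L(x^-,x)+\partial_1L(x,x^+)$$
vanishes identically, then $\theta\mapsto(x,-\partial_1L(x,x^+))$ parametrizes a $p/q$-circle.

Evaluate the derivatives of $\Lambda$ at $(x^+-x,h\circ x,h\circ x^+)$, and set
$$w=\Lambda_{r_0}+(\Lambda_{r_1})^-,\qquad a=\partial_1\partial_2L(x,x^+)\,x'(x')^+,$$
$$W=P^0L(x,x^+),\qquad T\eta=P^0(w\cdot\eta\circ x).$$
Thus $T\eta$ is the derivative of $W$ with respect to $h$ in the direction $\eta$. Direct differentiation gives
$$P(x'E)=W',\qquad x'\,\partial_xE[x'u]=x'uE'+\psi-\psi^-,\quad\text{where }\psi=a(u^+-u). \tag{1}$$

**The Newton step.** Suppose $T\eta=-W$. By the first identity in (1) and its derivative in $h$, the function $g=-x'(E+\partial_hE[\eta])$ satisfies $Pg=0$. Hence $\psi_0=\frac1q\sum_{l=1}^q l\,g(\cdot+l\omega)$ solves $\psi_0-\psi_0^-=g$. Put
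$$\psi=\psi_0-\frac{P(\psi_0/a)}{P(1/a)}.$$
Then $\psi-\psi^-=g$ and $P(\psi/a)=0$, so we can solve $u^+-u=\psi/a$ in the same way. By (1),
$$E+\partial_hE[\eta]+\partial_xE[x'u]=uE'. \tag{2}$$
The error of $(h+\eta,x+x'u)$ is therefore quadratic.

For several angles $\omega_j=2\pi p_j/q_j$ we have one $h$ and several $x_j$, and we write $E_j,T_j,P_j$, and so on. The task is to solve all the equations $T_j\eta=-W_j$ with a single $\eta$.

### 2.2. Admissible configurations

Let $S(c)=\{|\operatorname{Im}\theta|<c\}\subset\mathbb C/2\pi\mathbb Z$. A function is *real* if it equals $f^*(z)=\overline{f(\bar z)}$.

A *configuration* consists of real functions $h,x_1,\dots,x_m$ as above, heights $c_j>0$, and closed segments $\Gamma_j\subset\mathbb R+ic_j$ of length $2\pi/q_j$. Put
$$S_j^t=S(c_j+t),\qquad D^t=\bigcup_jx_j(S_j^t),$$
$$K(z)=\frac1{1-e^{iz}},\qquad \phi_{j,s}(z)=\frac{x_j'(s)}{w_j(s)}K(x_j(s)-z).$$
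The normalization of $\phi_{j,s}$ makes
$$w_j(\theta)\,\phi_{j,s}(x_j(\theta))-K(s-\theta) \tag{3}$$
regular at $\theta=s$. Indeed, $K(z)-i/z$ is holomorphic at $0$. The polar parts in (3) combine, in terms of divided differences, to
$$i\,\frac{w_j(\theta)\,x_j[s,s,\theta]-w_j[s,\theta]\,x_j[s,\theta]}{w_j(s)\,x_j[s,\theta]}. \tag{4}$$

Call the configuration *$M$-admissible* if $m,q_j,c_j,2/c_j\le M$ and the following hold.

**(A1)** On $S_j^{1/M}$ the map $x_j$ is a holomorphic $M$-bi-Lipschitz embedding, and $|w_j|,|a_j|,|P_j(1/a_j)|\ge1/M$. The function $h$ is holomorphic and bounded by $M$ on $D^{1/M}$. The function $\Lambda$ continues analytically along $(x_j^+-x_j,h\circ x_j,h\circ x_j^+)$, and is holomorphic and bounded by $M$ on the ball of radius $1/M$ about each such point.

**(A2)** $\operatorname{dist}\big(x_j(\Gamma_j),x_k(S_k^{1/M})\big)\ge1/M$ for $j\ne k$.

**(A3)** There are weights $\tau_j\in[1/M,1]$ and functions $b_{j,s}$, $s\in\Gamma_j$, holomorphic and bounded by $M$ on $D^{1/M}$, such that the kernels
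$$R_{jk}(s,\cdot)=T_k(\phi_{j,s}+b_{j,s})-\delta_{jk}P_j^0K(s-\cdot)$$
satisfy $\sum_j\tau_j\|R_{jk}\|<\tau_k/8$ for each $k$. The norm is the supremum over $\Gamma_j\times S_k^0$.

An $M$-admissible configuration is $M'$-admissible for all $M'\ge M$.

**Proposition 5.** *There is an absolute constant $A$ with the following property. Let a configuration be $M$-admissible, with $M\ge A$, and let $|E_j|\le e\le M^{-3A}$ on $S_j^{1/M}$ for all $j$. Then there are real holomorphic $\tilde h,\tilde x_j$ solving all the equations $E_j=0$, with*
$$|\tilde x_j-x_j|\le M^Ae\ \text{ on }S_j^t,\qquad|\tilde h-h|\le M^Ae\ \text{ on }D^t,\qquad t=M^{-A}.$$
*If all $b_{j,s}$ vanish, then $\tilde h-h$ extends holomorphically, with the same bound, to the points at distance greater than $1/M$ from the arcs $x_j(\Gamma_j)$ and their conjugates.*

*Proof.* The letter $C$ denotes absolute constants.

*Step 1: stability.* Let $\hat x_j$ be holomorphic near $\overline{S_j^t}$, and let $\hat h$ be holomorphic near the union of the images. Suppose they differ there from $x_j,h$ by at most $\delta$ in $C^3$, where $t+\delta\le M^{-C}$. By Cauchy estimates for the original data, the bounds in (A1) and (A2) persist up to a factor $2$, on $S_j^t$ and with $\Gamma_j+it$ in place of $\Gamma_j$.

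For $t>0$ and $s\in\Gamma_j+it$, put $b_{j,s}=b_{j,s_0}$, where $s_0$ is a nearest point of a finite $t$-dense subset of $\Gamma_j$. This is a step function of $s$. The kernels formed with the new data satisfy
$$\sup_{(\Gamma_j+it)\times S_k^t}|\hat R_{jk}|\le\|R_{jk}\|+M^C(t+\delta). \tag{5}$$
For the terms containing $b$ this follows from Cauchy estimates. For the other terms it follows from (A2) if $j\ne k$, and from (4) and the bi-Lipschitz bound if $j=k$.

Fix an absolute $B$ so large that $t,\delta\le M^{-B}$ implies all these statements and $\sum_j\tau_j\sup|\hat R_{jk}|\le\tau_k/4$.

*Step 2: a right inverse.* Let $g_j=P_j^0g_j$ be real, holomorphic in $S_j^t$ and continuous on its closure. Since $P_j^0K(s-\theta)=\sum_{l\ge1}e^{ilq_j(s-\theta)}$, the integral
$$\frac{q_j}{2\pi}\int_{\Gamma_j+it}g_j(s)\,P_j^0K(s-\theta)\,ds$$
is the negative-frequency part of $g_j$. Define
$$\mathcal Bg=\beta+\beta^*,\qquad\beta=\sum_j\frac{q_j}{2\pi}\int_{\Gamma_j+it}g_j(s)\,(\hat\phi_{j,s}+b_{j,s})\,ds .$$
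By injectivity and (A2), $\mathcal Bg$ is holomorphic on $\bigcup_k\hat x_k(S_k^t)$. Moreover $\hat T\mathcal B=\mathrm{Id}+\mathcal N$, where $\mathcal N$ has norm at most $1/2$ for the norm $\max_j\tau_j^{-1}\sup|g_j|$. Hence $\eta=\mathcal B(\mathrm{Id}+\mathcal N)^{-1}g$ solves $\hat T_k\eta=g_k$ for all $k$. For $0<\sigma<t$ it satisfies
$$|\eta|\le M^C\sigma^{-1}\max_j\sup|g_j|\quad\text{on }\bigcup_k\hat x_k(S_k^{t-\sigma}). \tag{6}$$

*Step 3: iteration.* Put $t_0=M^{-B}$, $\sigma_\nu=2^{-\nu}t_0/20$ and $t_{\nu+1}=t_\nu-5\sigma_\nu$, so that $t_\nu\downarrow t_0/2$. At stage $\nu$ we have maps $\hat x_j$ on $S_j^{t_\nu}$, a function $\hat h$ on the union of their images, and errors bounded by $e_\nu$, with $e_0=e$.

By (1), $|\hat W_j|\le M^Ce_\nu$. Solve $\hat T_j\eta=-\hat W_j$ by Step 2 with $t=t_\nu-\sigma_\nu$, and perform the Newton step for each $j$. By (6), (A1) and Cauchy estimates, the corrections are bounded in $C^3$ by $(M/\sigma_\nu)^Ce_\nu$ on $S_j^{t_\nu-4\sigma_\nu}$ and its image.

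If $e_\nu\le(\sigma_\nu/M)^{C}$, the corrected map sends $S_j^{t_{\nu+1}}$ well inside $\hat x_j(S_j^{t_\nu-4\sigma_\nu})$. The next stage is then defined, and (2) and Taylor's formula give
$$e_{\nu+1}\le(M/\sigma_\nu)^Ce_\nu^2 .$$
It follows that $e_\nu\le(M^Ce)^{2^\nu}$. For large $A$ the smallness conditions therefore hold at every stage, and the corrections sum to at most $M^Ae$. So Step 1 applies throughout.

The iteration converges on $S_j^{t_0/2}$ and on $D^{t_0/4}$, which lie in all the successive domains. If $b=0$, each $\eta$ is a Cauchy integral over arcs within $1/(2M)$ of the $x_j(\Gamma_j)$ and their conjugates. This gives the last assertion. ∎

## 3. Proof of Theorem 1

### 3.1. First order

Let $\omega=2\pi\rho$ with $\rho\in\{\rho_1,\rho_2\}$. At $h=1$, $x=\theta$ we have $E=0$, and $w=w^0$ and $a=-\Lambda_{dd}$ are nonzero constants. The linearization of $E$ in the direction $(\eta,u)$ is
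$$-\Lambda_{dd}(u^+-2u+u^-)-\Lambda_{dr_0}(\eta^+-\eta^-)+w^0\eta' .$$
Since $n\omega\equiv\omega \pmod{2\pi}$, it vanishes for $\eta=\cos n\theta$ and $u=\lambda(\rho)\sin n\theta$, where
$$\lambda(\rho)=\frac{nw^0-2\Lambda_{dr_0}\sin\omega}{4\Lambda_{dd}\sin^2(\omega/2)}.$$
For Birkhoff, symplectic and outer billiards this is, respectively,
$$-1-\frac{n-1}{\sin^2\pi\rho},\qquad-1-\frac{n-1}{2\sin^2\pi\rho},\qquad(n-1)\cot^2\pi\rho .$$
In each case $\lambda(\rho_1)\ne\lambda(\rho_2)$.

We impose the symmetry by multiplying all angles by $n$. This replaces $\Lambda(d,\cdot,\cdot)$ by $\Lambda(d/n,\cdot,\cdot)$ and $\omega_j$ by $n\omega_j$, and leaves the denominators $q_j$ unchanged. In the new variables,
$$h=1+\varepsilon\cos\theta+O(\varepsilon^2),\quad x_j=\theta+\varepsilon\lambda_j\sin\theta+O(\varepsilon^2),\quad w_j=w_j^0\big(1+\varepsilon\mu_j\cos\theta+O(\varepsilon^2)\big), \tag{7}$$
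with $\lambda_j=n\lambda(\rho_j)$ and some real $\mu_j$. Number the circles so that $\lambda:=\lambda_1-\lambda_2>0$.

### 3.2. A formal solution

For data of the form (7),
$$T_j/w_j^0=P_j^0+\varepsilon T_j^1+O(\varepsilon^2),\qquad T_j^1\eta=P_j^0(\lambda_j\eta'\sin\theta+\mu_j\eta\cos\theta).$$
Let $\Pi=P_1P_2$, the projection onto the frequencies divisible by $Q$. Note that $Q\ge3$. If $\chi=\Pi\chi$, then
$$P_j(\chi\sin\theta)=0,\qquad\Pi\,T_j^1(\chi\sin\theta)=\tfrac12\lambda_j\chi' .$$

Given $g_j=P_j^0g_j$, let $\chi$ be the solution of mean zero of $\frac12\lambda\chi'=\Pi(g_1/w_1^0-g_2/w_2^0)$. The functions $v_j=g_j/w_j^0-T_j^1(\chi\sin\theta)$ satisfy $\Pi v_1=\Pi v_2$. Therefore
$$\mathcal Sg:=\varepsilon^{-1}\chi\sin\theta+v_1+v_2-\Pi v_1\quad\text{satisfies}\quad T\mathcal Sg=g+O(\varepsilon). \tag{8}$$

Work first with formal series in $\varepsilon$ whose coefficients are trigonometric polynomials. By (8), $\mathcal S(T\mathcal S)^{-1}$ is a right inverse of $T$ that loses at most one power of $\varepsilon$.

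Start from the first-order terms in (7). The errors are $O(\varepsilon^2)$, and the $\varepsilon^2$-coefficients of $W_j$ have degree at most $2<Q$. For these coefficients $\chi=0$. So the first Newton correction is $O(\varepsilon^2)$ and leaves errors $O(\varepsilon^4)$. After that, errors $O(\varepsilon^l)$ give corrections $O(\varepsilon^{l-1})$ and new errors $O(\varepsilon^{2l-2})$. We obtain a real formal solution of the form (7).

Truncate it so that $E_j=O(\varepsilon^{9A+1})$ on $S(5)$. We show that the resulting configuration is $M$-admissible with $M=\varepsilon^{-3}$ when $\varepsilon$ is small. For heights near $1$, condition (A1) follows from (7).

### 3.3. Moving the poles

Let $\gamma_j=\cos(\pi/q_j)\ge0$. Since $q_1,q_2$ are not both $2$, we have $\gamma_1+\gamma_2\ge1/2$. Put
$$J_1=[-\pi/q_1,\pi/q_1],\qquad J_2=[\pi-\pi/q_2,\pi+\pi/q_2],$$
$$c_1=1,\qquad c_2=1+\tfrac12\varepsilon\lambda(\gamma_1-\gamma_2)\sinh1,\qquad\Gamma_j=J_j+ic_j .$$
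For $\{j,k\}=\{1,2\}$,
$$\operatorname{Im}x_k^{-1}(x_j(s))=\operatorname{Im}s+\varepsilon(\lambda_j-\lambda_k)\cos(\operatorname{Re}s)\sinh(\operatorname{Im}s)+O(\varepsilon^2).$$
If $\operatorname{Re}s\in J_j$ and $c_j\le\operatorname{Im}s\le3$, this gives
$$\big(\operatorname{Im}x_k^{-1}(x_j(s))-c_k\big)-\big(\operatorname{Im}s-c_j\big)\ge\tfrac12\varepsilon\lambda(\gamma_1+\gamma_2)\sinh1-O(\varepsilon^2)\ge\tfrac14\varepsilon\lambda . \tag{9}$$
Taking $s\in\Gamma_j$ proves (A2).

For (A3), fix $s_0\in\Gamma_{j_0}$ and let $j_0,j_1,\dots$ alternate between the two indices. Define recursively
$$\zeta_l=x_{j_l}(s_l),\qquad s_l'=x_{j_{l+1}}^{-1}(\zeta_l),$$
and let $s_{l+1}$ be a translate of $s_l'$ by a multiple of $2\pi/q_{j_{l+1}}$ with real part in $J_{j_{l+1}}$. Stop at the first $l=l_*$ with $\operatorname{Im}s_l'\ge3$. By (9), $l_*=O(1/\varepsilon)$. Also by (9), every $\zeta_l$ with $l\ge1$ is at distance at least a constant times $\varepsilon$ from $D^{1/M}$.

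Put $\varrho_k=(w_k/x_k')\circ x_k^{-1}=w_k^0(1+O(\varepsilon))$. By (3), (4) and (7),
$$T_kK(\zeta_l-\cdot)=\varrho_k(\zeta_l)\,P_k^0K(x_k^{-1}(\zeta_l)-\cdot)+O(\varepsilon), \tag{10}$$
with a remainder holomorphic on $S(4)$. Set
$$\eta=\sum_{l=0}^{l_*}\alpha_lK(\zeta_l-\cdot),\qquad\alpha_0=\frac1{\varrho_{j_0}(\zeta_0)},\qquad\alpha_{l+1}=-\alpha_l\,\frac{\varrho_{j_{l+1}}(\zeta_l)}{\varrho_{j_{l+1}}(\zeta_{l+1})}.$$
The term with $l=0$ is $\phi_{j_0,s_0}$. The $\alpha_l$ are uniformly bounded, because $|\alpha_{l+1}/\alpha_l|=1+O(\varepsilon)$.

The function $P_k^0K(s-\cdot)$ depends only on $s$ modulo $2\pi/q_k$. So the main terms of (10) at $s_l'$ and $s_{l+1}$ cancel. Only those at $s_0$ and $s_{l_*}'$ remain, and the latter is bounded on $S(2)$. The $O(1/\varepsilon)$ remainders have bounded sum. Hence
$$T_k\eta=\delta_{j_0k}P_k^0K(s_0-\cdot)+g_k,\qquad g_k=O(1)\text{ on }S(2).$$

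By Cauchy estimates in (8), $\mathcal Sg=O(1/\varepsilon)$ on $S(7/4)$ and $T\mathcal Sg-g=O(\varepsilon)$ on $S(3/2)$. Take
$$b_{j_0,s_0}=\eta-\phi_{j_0,s_0}-\mathcal Sg .$$
This function is holomorphic and $O(\varepsilon^{-2})$ on $D^{1/M}$, and it gives $\|R_{jk}\|=O(\varepsilon)$. Thus (A3) holds with $\tau_1=\tau_2=1$.

Proposition 5 now gives an exact solution of the form (7). The table is close to the disc in a complex strip, so it has positive curvature. It has $n$-fold symmetry with $n\ge4$ and nonconstant $h$, so it is not an ellipse. For Birkhoff billiards and $\rho_j<1/2$, the caustic is close to a circle of radius $\cos\pi\rho_j$, hence analytic and strictly convex. ∎

## 4. Proof of Theorem 2

### 4.1. Approximate circles near the boundary

In all three models $L$ extends analytically and antisymmetrically across the diagonal; for Birkhoff billiards we use the signed chord length. Hence
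$$L(x,y)=L_0(y)-L_0(x)+(y-x)^3\ell(x,y),$$
with $\ell$ symmetric. Let $\gamma$ be the boundary parametrization and $\varkappa$ the curvature. For Birkhoff, symplectic and outer billiards, $\ell(x,x)$ equals
$$-\varkappa^2|\gamma'|^3/24,\qquad-\det(\gamma',\gamma'')/6,\qquad(h+h'')^2/24 .$$
As $\omega\to0$ we have $w=\omega x'\,\Phi(x)+O(\omega^2)$, where $\Phi$ is $\varkappa h$, $2h$ and $h+h''$ respectively. None of these functions vanishes on the real line.

Let $X$ be the *Lazutkin parametrization*: the lifted circle diffeomorphism with $X(0)=0$ and $\ell(X,X)X'^3$ constant. Use the coordinate $\xi=X^{-1}(x)$. Up to a constant factor and the terms $L_0$, the generating function becomes
$$(\xi_1-\xi_0)^3+\mathsf k\big(\tfrac{\xi_0+\xi_1}2\big)(\xi_1-\xi_0)^5+O\big((\xi_1-\xi_0)^7\big).$$

Look for a formal solution $\xi=\theta+\sum_{l\ge1}\omega^{2l}G_l(\theta)$. The error $E$ is odd in $\omega$. Its coefficient of $\omega^{2l+3}$ is $-6G_l''$ plus a function determined by $G_1,\dots,G_{l-1}$. Once the lower coefficients vanish, this function has mean zero, because $\int_0^{2\pi}\xi'E\,d\theta=0$ identically. So all the $G_l$ exist, and the first equation is $6G_1''=-4\mathsf k'$.

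*We may assume that $\mathsf k$, and hence $G_1$, is nonconstant.* Up to a constant factor, $\mathsf k\circ X^{-1}$ is the coefficient obtained with the local normalization $|\ell|X'^3=1$. That coefficient is an analytic function on the connected set of finite jets of $h$ with $h>0$ and positive curvature. On discs it is a nonzero multiple of a nonzero power of the radius, so it is nonconstant on every open set of jets. An arbitrarily small trigonometric polynomial can change the jet at one point and keep it at another. This makes $\mathsf k$ nonconstant. By a further small perturbation, we may assume that the table is not an ellipse.

Fix $c>0$ so small that the following holds. The same $c$ serves for all sufficiently small perturbations just made.

**(P1)** $X$ is a holomorphic embedding near $\overline{S(c)}$. Near $\mathcal L=X(\overline{S(c)})$ the function $h$ is holomorphic, and $\ell(z,z)$, $\Phi$ and, for Birkhoff billiards, $h^2+h'^2$ have no zeros. The function $\mathsf k$ is nonconstant.

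Under (P1), all the $G_l$ are holomorphic on a strip wider than $S(c)$. For any $N$, truncation gives
$$x=X\big(\theta+\omega^2G_1+O(\omega^4)\big),\qquad E=O(\omega^N), \tag{11}$$
on such a strip, which is independent of $\omega$. There $|w|$ is comparable to $\omega$, and $a/\omega$ tends to a nonzero constant.

### 4.2. Adding one circle

Suppose we have (P1) and $m\ge0$ exact circles satisfying the following.

**(P2)** The configuration is admissible for some $M$, with all $b_{j,s}=0$. The function $h$ is holomorphic near $\mathcal L\cup\overline{D^0}$.

**(P3)** The arcs $x_j(\Gamma_j)$ are disjoint from $\mathcal L$, and some point of $X(\mathbb R+ic)$ lies outside $\overline{D^0}$.

For $m=0$ these follow from (P1). We show that for every large $q$ a $1/q$-circle can be added, keeping (P1)–(P3), by corrections that tend to zero as $q\to\infty$.

Choose an interval $J$ with $X(J+ic)$ disjoint from $\overline{D^0}$. Since $G_1$ is real, periodic and nonconstant, the analytic function $v(\theta)=\operatorname{Im}G_1(\theta+ic)$ is nonconstant on $J$. Choose $\theta_1,\theta_2\in J$ and $\beta$ with $v(\theta_2)<\beta<v(\theta_1)$.

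Let $\omega=2\pi/q$, let $x_{m+1}$ be given by (11), and put
$$c_{m+1}=c-\beta\omega^2,\qquad\Gamma_{m+1}=[\theta_1,\theta_1+\omega]+ic_{m+1},\qquad\tau_{m+1}=q^{-2}.$$
In the coordinate $\xi$, the upper boundary of the new annulus is
$$\operatorname{Im}\xi=c+\omega^2\big(v(\operatorname{Re}\xi)-\beta\big)+O(\omega^4).$$
Hence, for some $c'>0$ independent of $q$,
$$\operatorname{dist}\big(x_{m+1}(\Gamma_{m+1}),\mathcal L\big)\ge c'q^{-2},\qquad\operatorname{dist}\big(X(\theta_2+ic),x_{m+1}(S_{m+1}^0)\big)\ge c'q^{-2}. \tag{12}$$

We check that the enlarged configuration is $q^3$-admissible with $b=0$. Condition (A1) follows from §4.1. Condition (A2) follows from (P3), because the new annulus tends to $\mathcal L$ and the new arc tends to the point $X(\theta_1+ic)$. For (A3) there are two kinds of new kernels.

* For $k\le m$ we have $\|R_{m+1,k}\|=O(q)$. Indeed, $1/w_{m+1}=O(q)$ and the pole stays away from the old annuli. So $\tau_{m+1}\|R_{m+1,k}\|\to0$, and the old strict inequalities persist.
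* For $j\le m+1$, the kernel $R_{j,m+1}$ is $P_{m+1}^0$ applied to a function that is holomorphic and uniformly bounded on a fixed strip wider than $S(c)$. This follows from (P3) if $j\le m$, and from (3) and (4) if $j=m+1$. Since $P^0_{m+1}$ keeps only frequencies of modulus at least $q$, these kernels are exponentially small in $q$. This gives the inequality for $k=m+1$.

Apply Proposition 5. By taking $N$ large in (11), we make the corrections smaller than any prescribed power of $1/q$. By (12) and the last assertion of the proposition, the correction of $h$ is also holomorphic and this small on the $q^{-3}$-neighbourhood of $\mathcal L$. The Lazutkin parametrization changes correspondingly little, since $X^{-1}$ is a normalized primitive of $\ell(z,z)^{1/3}$.

Before the correction, the enlarged configuration satisfies the nonvanishing, separation and kernel conditions in (P1)–(P3) with margins at least a fixed power of $1/q$. For (P3) this is (12). By Cauchy estimates and (5), these conditions survive the correction when $N$ is large. This completes the inductive step.

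### 4.3. The limit

Choose $q_1<q_2<\cdots$ increasing so fast that the corrections are summable, with arbitrarily small sum. The sets $\mathcal L$ then contain a fixed strip, on which the functions $h$ converge. Each $x_j$ converges on $S(c_j)$.

At each step we also require the later corrections to be small enough to preserve, in the limit, positive curvature, non-ellipticity, and $x_j'>0$ on $\mathbb R$ for the circles already built. The limit solves $E_j=0$ for every $j$.

For Birkhoff billiards, the chords of the new circle converge to the tangent lines of the boundary, with all derivatives, as $q\to\infty$. Their envelope is therefore analytic and strictly convex. Strict convexity is an open condition, and we preserve it in the same way. ∎

## 5. Proof of Theorem 3

This section is independent of §§2–4, and we reuse some letters.

### 5.1. The elliptic billiard

We recall classical facts; see [CF, PR] or [H, §2]. Parametrize the ellipse by $\gamma(t)=(a\sin t,-b\cos t)$ with $a>b$. For the confocal caustic with semiaxes $\sqrt{a^2-J^2}$ and $\sqrt{b^2-J^2}$, put
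$$\kappa=\frac{a^2-b^2}{a^2-J^2},\qquad\Theta(t)=\frac{\int_0^t(1-\kappa\sin^2s)^{-1/2}ds}{\int_0^{2\pi}(1-\kappa\sin^2s)^{-1/2}ds},\qquad\rho=2\Theta\big(\arcsin(J/b)\big).$$
The map $J\mapsto\rho$ is an odd analytic diffeomorphism of $(-b,b)$ onto $(-1/2,1/2)$. We use $\rho$ as the parameter. Then $\kappa'(0)=0$, and $\kappa'(\rho)>0$ for $\rho>0$.

Along this caustic, the impact following $t$ is
$$f_\rho(t)=\Theta_\rho^{-1}(\Theta_\rho(t)+\rho),$$
and the sine of the angle with the tangent is $J/|\gamma'(t)|$. The function $\Theta_\rho$ is odd, and $\Theta_\rho(t+\pi)=\Theta_\rho(t)+1/2$. For $\rho=p/q$ put
$$\Sigma_\rho\eta=\sum_{j=0}^{q-1}\eta\circ f_\rho^j .$$

**Fact 6.** *If $\eta\in L^2(\mathbb R/2\pi\mathbb Z)$ and $\Sigma_\rho\eta$ is constant for every rational $\rho\in I$, then $|\gamma'|^2\eta$ is a trigonometric polynomial of degree at most $2$.*

These $\eta$ are the infinitesimal deformations through ellipses. Fact 6 is the interior-band classification theorem of [H]. For $I=(0,1/2)$ it already follows from the basis theorem of [KS], which says that five elliptic motions and the two dynamical modes of each caustic $1/q$, $q\ge3$, form a basis of $L^2$. Indeed, a solution $\eta$ is orthogonal to all the dynamical modes, so the space of solutions has dimension at most five.

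### 5.2. The key lemma

Let $\mathcal Q$ be the set of reduced fractions in $I$ with odd denominator.

**Lemma 7.** *Let $V:\mathbb R\to[-\infty,0]$ be upper semicontinuous, even and $\pi$-periodic. Suppose that for all $t$ and all $\rho=p/q\in\mathcal Q$,*
$$V(t)\le\max_{0<j<q}\big[V(f_\rho^jt)+\log(f_\rho^j)'(t)\big]. \tag{13}$$
*Then $V\equiv-\infty$.*

*Proof.* Suppose not. Put $g_\rho(t)=\frac12\log(1-\kappa(\rho)\sin^2t)$ and $G_\rho=V+g_\rho$. Up to a constant, $g_\rho=-\log\Theta_\rho'$. So (13) reads
$$G_\rho(t)\le\max_{0<j<q}G_\rho(f_\rho^jt). \tag{14}$$

*Step 1: maximizers.* For $\rho\in I$ choose a maximizer $\tau(\rho)\in[0,\pi/2]$ of $G_\rho$. If $\rho<\rho'$, then $g_{\rho'}-g_\rho$ is strictly decreasing on $[0,\pi/2]$. Hence, on this interval, every maximizer for $\rho'$ is at most every maximizer for $\rho$. In particular $\tau$ is monotone, and so differentiable almost everywhere.

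If $\tau(\rho)=0$, take $\rho'>\rho$ in $\mathcal Q$. The only maximizers of $G_{\rho'}$ on the circle are $0$ and $\pi$. They lie on different orbits because the denominator is odd, and this contradicts (14). The value $\pi/2$ is excluded in the same way. So $0<\tau<\pi/2$.

Let $\rho_0$ be an irrational point of differentiability of $\tau$, and let $t_0=\tau(\rho_0)$. Constants below may depend on $\rho_0$. For $\rho$ near $\rho_0$ and $t\in[0,\pi/2]$ we can write
$$G_\rho(t)-G_\rho(t_0)=U(t)-H(\rho,t)(\rho-\rho_0)(t-t_0), \tag{15}$$
where $U=G_{\rho_0}-G_{\rho_0}(t_0)\le0$ and $H$ lies between two positive constants.

The maximum of (15) in $t$ is nonnegative and is attained at $\tau(\rho)=t_0+O(\rho-\rho_0)$. Therefore this maximum is at most $C(\rho-\rho_0)^2$, and $U(\tau(\rho))\ge-C(\rho-\rho_0)^2$. Applying the upper bound with $\rho-\rho_0=-\epsilon(t-t_0)$, for a small fixed $\epsilon>0$, gives
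$$U(t)\le-c(t-t_0)^2\quad\text{on }[0,\pi/2],\qquad c>0. \tag{16}$$

*Step 2: a resonance.* Fix $B\ge1$. Let $\rho=p/q\in\mathcal Q$ and $\delta=|\rho-\rho_0|$, with $q\delta$ sufficiently small. Let $t=\tau(\rho_1)$ with $|\rho_1-\rho_0|\le B\delta$. By Step 1, $G_\rho(t)-G_\rho(t_0)\ge-C\delta^2$.

By (14), some $f_\rho^jt$ with $0<j<q$ has $G_\rho(f_\rho^jt)\ge G_\rho(t)$. Write $f_\rho^jt\equiv\pm\tilde t\pmod\pi$ with $\tilde t\in[0,\pi/2]$. By (15) and (16), $\tilde t=t_0+O(\delta)$.

The plus sign would put $jp/q$ within $O(\delta)$ of $\frac12\mathbb Z$. This is impossible, since for odd $q$ that distance is at least $1/(2q)$. So the sign is minus, and
$$\tilde t=t_0+O(\delta),\qquad\Theta_\rho(t)+\Theta_\rho(\tilde t)\in\tfrac1{2q}\mathbb Z,\qquad G_\rho(\tilde t)\ge G_\rho(t). \tag{17}$$

Put $\vartheta=4\Theta_{\rho_0}(t_0)$, and let $\|\cdot\|$ denote the distance to $\mathbb Z$. From (17),
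$$\|q\vartheta\|\le C\|q\rho_0\|\quad\text{for all odd }q. \tag{18}$$
Here non-reduced fractions follow from reduced ones by multiplication. The case where $\|q\rho_0\|$ is not small is absorbed in $C$.

Let $\mathcal H\subset(\mathbb R/\mathbb Z)^2$ be the closed subgroup generated by $2(\rho_0,\vartheta)$. It projects onto the first factor. By (18), the coset $(\rho_0,\vartheta)+\mathcal H$ meets the fibre over $0$ exactly at the origin. So this coset equals $\mathcal H$, and $\mathcal H$ is the graph of a continuous endomorphism of $\mathbb R/\mathbb Z$. Hence $\vartheta=m\rho_0+l$ for some integers $m,l$.

This holds for almost every $\rho_0\in I$. So there are fixed $m,l$ and a set $Z$ of such points, of positive measure, on which
$$\tau(\rho)=t_*(\rho):=\Theta_\rho^{-1}\big((m\rho+l)/4\big).$$
We have $m\ne0$, since otherwise $t_*\equiv l\pi/2\notin(0,\pi/2)$. The function $t_*$ is analytic on $[0,1/2)$, and it is nonconstant because $t_*(0)=l\pi/2$. The point $t_*(\rho)$ is the fixed point of the involution
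$$\sigma_\rho(t)=\Theta_\rho^{-1}\big((m\rho+l)/2-\Theta_\rho(t)\big).$$

*Step 3: the involutions preserve a common metric.* Now take $\rho_0\in Z$ to be a density point of $Z$ with $t_*'(\rho_0)\ne0$. Restrict $Z$ to a small neighbourhood of $\rho_0$, and put $Z_*=t_*(Z)$. Then $t_0$ is a density point of $Z_*$.

Take $\rho=p/q\in\mathcal Q$ along a sequence with $q\delta\to0$; one exists because $\rho_0$ is irrational. For $t\in Z_*$ with $t=t_0+O(\delta)$, apply (17). The numbers $\Theta_\rho(t)+\Theta_\rho(\tilde t)$ and $(m\rho+l)/2$ both lie in $\frac1{2q}\mathbb Z$ and differ by $O(\delta)$, so they are equal. Thus $\tilde t=\sigma_\rho t$ and $G_\rho(\sigma_\rho t)\ge G_\rho(t)$.

The map $\sigma_\rho$ sends $[t_0-\delta,t_0+\delta]$ into an $O(\delta)$-neighbourhood of $t_0$, with derivative close to $-1$. By density, both $t$ and $\sigma_\rho t$ lie in $Z_*$ for a set of $t$ of positive measure in this interval. For these $t$ the inequality holds in both directions, so
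$$V(\sigma_\rho t)+\log|\sigma_\rho'(t)|=V(t). \tag{19}$$

For $t_i=t_*(\rho_i)\in Z_*$, maximality gives
$$g_{\rho_2}(t_1)-g_{\rho_2}(t_2)\le V(t_2)-V(t_1)\le g_{\rho_1}(t_1)-g_{\rho_1}(t_2).$$
Hence $V|_{Z_*}$ has derivative $F'$ at non-isolated points, where $F$ is an analytic function near $t_0$ defined by $F'(t_*(\rho))=-g_\rho'(t_*(\rho))$.

Differentiate (19) along the set where it holds. The analytic function
$$F\circ\sigma_\rho+\log|\sigma_\rho'|-F$$
then has zero derivative on a set of positive measure. It vanishes at $t_*(\rho)$, so it vanishes on a fixed neighbourhood of $t_0$. This holds for a sequence $\rho\to\rho_0$, and hence by analyticity for all $\rho$ near $\rho_0$. With $y'=e^F$ we obtain
$$y(\sigma_\rho t)+y(t)=c(\rho)\quad\text{near }(t_0,\rho_0), \tag{20}$$
for some function $c(\rho)$.

*Step 4: continuation to $\rho=0$.* The function $\Psi=\partial_\rho\sigma_\rho/\partial_t\sigma_\rho$ is analytic on $\mathbb R\times[0,1/2)$. By (20) it equals $-c'(\rho)/y'(t)$ on an open set. Hence
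$$\Psi(t,\rho)\Psi(s,\rho')=\Psi(s,\rho)\Psi(t,\rho')$$
everywhere. Since $\kappa'(0)=0$, we have $\Psi(t,0)=-m/(2\Theta_0'(t))\ne0$. So $\Psi(t,\rho)=\beta(\rho)/\Theta_0'(t)$ for some analytic $\beta$.

This is a transport equation for $\sigma_\rho(t)$. Its solution is
$$\sigma_\rho=\sigma_0\circ\Theta_0^{-1}\Big(\Theta_0+\int_0^\rho\beta\Big),\qquad\sigma_0(t)=l\pi-t .$$
Thus $\sigma_0\circ\sigma_\rho$ preserves the probability measure $d\Theta_0$ on the circle. On the other hand,
$$\sigma_0\circ\sigma_\rho=\Theta_\rho^{-1}(\Theta_\rho-m\rho/2).$$
For irrational $\rho$, its only invariant probability measure is $d\Theta_\rho$. So $\Theta_\rho=\Theta_0$, contradicting $\kappa(\rho)>\kappa(0)$. ∎

### 5.3. An estimate from finitely many caustics

Write $\|\cdot\|_r$ for the $C^r$ norm.

**Proposition 8.** *There are a finite set $\mathcal R_0\subset\mathcal Q$, an integer $r\ge2$ and a constant $C$ such that, for every ellipse close enough to $\mathcal E$ and every periodic $\eta\in C^r$,*
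$$\|\eta\|_r\le C\Big(\|\eta\|_{r-1}+\sum_{\rho\in\mathcal R_0}\|(\Sigma_\rho\eta)^{(r)}\|_0\Big). \tag{21}$$

*Proof.* Put $V_0=0$ and
$$V_n(t)=\min\Big\{V_{n-1}(t),\ \min_{\rho=p/q\in\mathcal Q,\ q\le n}\ \max_{0<j<q}\big[V_{n-1}(f_\rho^jt)+\log(f_\rho^j)'(t)\big]\Big\}.$$
These functions are continuous, even and $\pi$-periodic. They decrease to a function satisfying the hypotheses of Lemma 7, hence to $-\infty$. By compactness, $V_N<-1$ everywhere for some $N$. This inequality persists for nearby ellipses, since $V_N$ depends continuously on the ellipse.

Let $\mathcal R_0$ consist of the fractions in $\mathcal Q$ with $q\le N$, and let $Y$ denote the bracket in (21). Differentiating $\Sigma_\rho\eta$ exactly $r$ times gives, for $\rho\in\mathcal R_0$,
$$|\eta^{(r)}(t)|\le\sum_{0<j<q}\big((f_\rho^j)'(t)\big)^r\,|\eta^{(r)}(f_\rho^jt)|+C_rY .$$
At each $t$, use the choice that realizes the minimum defining $V_n(t)$. Induction on $n\le N$ gives
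$$|\eta^{(r)}(t)|\le n!\,e^{rV_n(t)}\|\eta^{(r)}\|_0+C_{n,r}Y .$$
Take $n=N$ and choose $r\ge2$ with $N!\,e^{-r}\le1/2$. The first term on the right is then absorbed. ∎

### 5.4. The nonlinear problem

As in [ADK, KS], we compare the table with a well-chosen ellipse and use interpolation. Let $k=r+6$, and enumerate $I\cap\mathbb Q$. If Theorem 3 fails, there are non-elliptic tables $\Omega_n$ converging to $\mathcal E$ in $C^k$ such that $\Omega_n$ has a $\rho$-circle for each of the first $n$ rationals.

Fix five points of $\mathcal E$, and let $\mathcal E_n$ be the conic through five points of $\partial\Omega_n$ converging to them. For large $n$ it is an ellipse, and $\mathcal E_n\to\mathcal E$. Write
$$\partial\Omega_n=\{\gamma_n+\eta_n|\gamma_n'|\,\nu_n\},$$
where $\gamma_n$ is the parametrization of §5.1 in the principal axes of $\mathcal E_n$, and $\nu_n$ is the outward unit normal. Then $\eta_n\not\equiv0$ and $\|\eta_n\|_{r+6}\to0$. Moreover, $\eta_n$ has five zeros that converge to five distinct points.

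Fix $\rho=p/q\in I$. On an ellipse, consider the perimeter of inscribed $p/q$-polygons with one vertex $t$ fixed. The Poncelet polygon through $t$ is a nondegenerate critical point. Indeed, its endpoints are not conjugate, because $\partial_\rho f_\rho^q(t)=q/\Theta_\rho'(t)\ne0$ at $\rho=p/q$.

By the implicit function theorem, $\Omega_n$ has a unique nearby critical polygon with vertex $t$. Let $W_n(t)$ be its perimeter. The first variation of the perimeter in the direction $\eta$ is $2J\,\Sigma_\rho\eta$. Taylor's formula gives, uniformly for large $n$,
$$\|W_n-\text{const}-2J\,\Sigma_\rho\eta_n\|_r\le C_\rho\|\eta_n\|_{r+3}^2, \tag{22}$$
where $J$ and $\Sigma_\rho$ refer to $\mathcal E_n$.

The only periodic orbits of $\mathcal E$ with rotation number $\rho$ are its Poncelet polygons. By compactness of the closed phase cylinder, the orbits on the $\rho$-circle of $\Omega_n$ are uniformly close to them. They are therefore the critical polygons just described. They obey the reflection law at the vertex $t$ too, so $W_n'\equiv0$.

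Now (22) and the interpolation inequality $\|\eta\|_{r+3}^2\le C\|\eta\|_r\|\eta\|_{r+6}$ show that $\zeta_n=\eta_n/\|\eta_n\|_r$ satisfies
$$\|(\Sigma_\rho\zeta_n)'\|_{r-1}\le C_\rho\|\eta_n\|_{r+6}\to0\qquad\text{for every }\rho\in I\cap\mathbb Q .$$

By Proposition 8, $\|\zeta_n\|_{r-1}$ stays bounded away from zero. By Arzelà–Ascoli, a subsequence converges in $C^{r-1}$ to some $\zeta\ne0$. This limit has five distinct zeros, and $\Sigma_\rho\zeta$ is constant for every rational $\rho\in I$. By Fact 6, $|\gamma'|^2\zeta$ is a nonzero trigonometric polynomial of degree at most $2$. It has at most four zeros, a contradiction. ∎

### 5.5. Proof of Corollary 4

We use Innami's theorem [I2] in the form of [AB, Theorem 2]: a table with a sequence of convex caustics, not necessarily smooth, whose rotation numbers tend to $1/2$ is an ellipse.

If the corollary fails, there are non-elliptic $\Omega_N\in\mathcal K$ with convex rational caustics for all $p/q\in(0,1/2)$, $q\le N$. A subsequence converges in $C^\infty$ to some $\Omega\in\mathcal K$.

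For each rational $\rho\in(0,1/2)$, Blaschke's selection theorem gives a convex limit of the corresponding caustics. Its supporting lines form a $\rho$-circle of $\Omega$. If some limit has empty interior, $\Omega$ is an ellipse by the string construction. Otherwise it is an ellipse by Innami's theorem. It is not a disc, so Theorem 3 shows that the tables of the subsequence are eventually ellipses. This is a contradiction. ∎
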